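\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=2.5cm, right=2.5cm, top=2.5cm, bottom=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Ob}{\mathcal O}
\newcommand{\Zb}{\bar Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title[Obstruction flat CR three-manifolds]{Non-spherical obstruction flat CR structures on compact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact, strictly pseudoconvex, obstruction flat CR three-manifold need not be spherical, even if it bounds a domain in a complex surface. Uncountably many inequivalent examples exist on every circle bundle of Euler number $-e$ over a surface of genus $g$ with $1\le e\le g-2$, and on all but three of the Brieskorn homology spheres $\Sigma(p,q,r)$ with $pqr$ even. We solve a restricted equation in a class of deformations selected by a circle action and a finite group. A criticality principle then shows that the obstruction function is constant, and this constant changes sign along the family of solutions.
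\end{abstract}

\maketitle

\section{Introduction}

Since the work of Fefferman \cite{F}, the complex Monge-Amp\`ere equation has been a main source of invariants in CR geometry. On a strictly pseudoconvex domain it has a unique solution, due to Cheng and Yau \cite{CY}, whose boundary expansion contains logarithms, see Lee and Melrose \cite{LM}. Graham \cite{G1} showed that the solution is smooth up to the boundary exactly when one local CR invariant vanishes, the \textit{obstruction function} $\Ob$. In $\mathbb C^2$, this invariant is also a nonzero multiple of the boundary value of the logarithmic coefficient in the Bergman kernel, see \cite{G2}.

In dimension three, $\Ob$ is obtained by differentiating twice the Cartan tensor $Q$. The latter vanishes precisely for \textit{spherical} structures, those locally equivalent to $S^3$ or to the Heisenberg group $\mathbb H^1$. This paper deals with the problem
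\begin{equation*}
\left\{
\begin{array}{ll}
\Ob=0 & \mbox{on } N,\\
Q\not\equiv 0, &
\end{array}\right.\tag{\textbf{OF}}
\end{equation*}
where the unknown is a strictly pseudoconvex CR structure on a three-manifold $N$. Local solutions abound by \cite{G1}. The question whether there is a solution on a \textit{compact} manifold, that is, whether compact obstruction flat CR three-manifolds must be spherical, has been studied by Ebenfelt \cite{E} and by Curry and Ebenfelt \cite{CE1,CE2,CE3} in connection with a strong form of the Ramadanov conjecture. Our main result answers it.

\begin{theorem}\label{main}
Let $N$ be one of the following manifolds$:$
\begin{enumerate}
\item[{\rm (i)}] the circle bundle of Euler number $-e$ over a closed oriented surface of genus $g$, where $1\le e\le g-2;$
\item[{\rm (ii)}] the Brieskorn homology sphere $\Sigma(p,q,r)$, where $2\le p<q<r$ are pairwise coprime, $pqr$ is even, and $(p,q,r)\ne(2,3,5),(2,3,7),(2,3,11)$.
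\end{enumerate}
Then $N$ carries a $C^{12}$-continuous family $\{J_t\}_{0\le t<t_0}$ of $C^\infty$ strictly pseudoconvex CR structures such that $J_0$ is spherical and $J_t$ solves {\rm(\textbf{OF})} for every $t>0$. Each $(N,J_t)$ bounds a relatively compact strictly pseudoconvex domain in a complex surface, and uncountably many of them are mutually CR inequivalent.
\end{theorem}

In particular, these CR manifolds embed in some $\mathbb C^n$, by Grauert \cite{Gr}.

To the best of our knowledge, the earlier results for compact three-manifolds are all rigidity theorems. Problem (\textbf{OF}) has no solution with a transverse symmetry \cite{E,CE1}. It has none among boundaries in $\mathbb C^2$ that admit a suitable approximately tangent holomorphic vector field \cite{CE2}, and none near the standard sphere, whether embeddable or not \cite{CE3}. Theorem \ref{main} shows that the last result fails for other spherical manifolds. In dimensions five and higher, compact non-spherical examples are known, see Takeuchi \cite{T} and Ebenfelt, Xiao and Xu \cite{EXX}. They have a transverse symmetry, so they have no analogue in dimension three.

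Our use of a finite symmetry group is inspired by the scheme by which Krist\'aly \cite{K}, following Ding \cite{D}, found nodal solutions of the fractional Yamabe problem on $\mathbb H^n$. There, a non-compact group of CR automorphisms makes the problem degenerate. One removes it by passing to a symmetry class, solves the problem in that class, and returns to the full equation by the principle of symmetric criticality \cite{P}. The equation $\Ob=0$ is similar. It is the Euler-Lagrange equation of the total $Q'$-curvature of hypersurfaces, and its linearization is a CR intertwining operator of order eight, see Hirachi, Marugame and Matsumoto \cite{HMM}. However, the degeneracy now comes from the infinite-dimensional algebra of holomorphic vector fields, so different tools are needed.

We start from a spherical circle bundle and consider deformations which have only non-negative weights under the circle action and are invariant under a finite group $G$. The data are chosen so that there are no invariant holomorphic vector fields of low positive weight. In this class we solve a restricted problem by the implicit function theorem. The role of symmetric criticality is played by Proposition \ref{critical}, which says that every restricted solution has \textit{constant} obstruction function. To leading order this constant is an explicit Hermitian form, and over a hyperbolic base the form can be indefinite.

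Two further ideas are borrowed. Deformations with one-sided Fourier series, and their extension to the disc bundle, go back to Burns and Epstein \cite{BE}, Bland and Duchamp \cite{BD}, and Bland \cite{B}. A second-order analysis of $\int\Ob$ underlies the rigidity of the sphere in \cite{CE3}, which is the work closest to ours.

\medskip

\textit{Plan of the paper.} Section \ref{sec2} fixes the notation and the function spaces. Theorem \ref{main} is proved in Section \ref{sec3}. We study the linearization in \S\ref{sec31}, the restricted problem in \S\ref{sec32}, regularity and fillings in \S\ref{sec33}, and the choice of the bundles and groups in \S\ref{sec34}. The proof is completed in \S\ref{sec35}.

\section{Preliminaries}\label{sec2}

\subsection{Pseudohermitian invariants}
Let $M$ be a compact strictly pseudoconvex CR three-manifold with contact form $\theta$ and Reeb field $T$. Let $Z_1$ be a local $(1,0)$-field such that the coframe $(\theta,\theta^1,\theta^{\bar1})$ dual to $(T,Z_1,Z_{\bar1})$ satisfies $d\theta=i\theta^1\wedge\theta^{\bar1}$. The connection form $\omega=-\bar\omega$, the torsion $A=A_{\bar1\bar1}$ and the Webster curvature $R$ are determined by
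\begin{equation}\label{structure}
d\theta^1=\theta^1\wedge\omega+A\,\theta\wedge\theta^{\bar1},\qquad d\omega\equiv R\,\theta^1\wedge\theta^{\bar1}\mod\theta .
\end{equation}
We write $\nabla_0,\nabla_1,\nabla_{\bar1}$ for the covariant derivatives. Integrals and the Hermitian product $\langle\cdot,\cdot\rangle$ refer to $\theta\wedge d\theta$, and $\nabla_1^*=-\nabla_{\bar1}$. Up to nonzero constant factors, the Cartan tensor $Q=Q_{\bar1\bar1}$ and the obstruction function are
\begin{equation}\label{QO}
Q=\frac16\nabla_{\bar1}\nabla_{\bar1}R-\frac i2RA-\nabla_0A+\frac{2i}3\nabla_{\bar1}\nabla_1A,\qquad
\Ob=\nabla_1\nabla_1Q+i\bar AQ .
\end{equation}
We take these formulas and the following facts from Cheng and Lee \cite{CL} and from \cite{CE1}:
\begin{itemize}
\item $M$ is spherical if and only if $Q\equiv0$;
\item $\Ob$ is real-valued;
\item the measure $|Q|\,\theta\wedge d\theta$ does not depend on $\theta$.
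\end{itemize}

\subsection{Circle bundles and weights}\label{sec22}
Let $\Sigma$ be a closed Riemann surface of genus $g\ge2$, with its metric of curvature $-1$ and its canonical bundle $K$. Let $L\to\Sigma$ be a holomorphic line bundle of degree $e>0$, with a Hermitian metric of constant curvature. From now on, $M$ is the unit circle bundle of $L^{-1}$, and $\theta$ is the multiple of the connection form for which $d\theta$ is the area form of $\Sigma$. Then $A=0$ and $R=-1$, so $M$ is spherical.

Let $E^j$ be the pull-back of $K^j$ to $M$, and identify $\overline{E^j}$ with $E^{-j}$. The derivatives $\nabla_1$ and $\nabla_{\bar1}$ of this background structure will be denoted by
$$Z:C^\infty(E^j)\to C^\infty(E^{j+1}),\qquad \Zb:C^\infty(E^j)\to C^\infty(E^{j-1}),$$
and we put $Y=-i\nabla_0$. The circle action splits every section into Fourier components, $v=\sum_{w\in\mathbb Z}v_w$. The sections of $E^j$ of \textit{weight} $w$ are the sections of $K^j\otimes L^w$ over $\Sigma$. On them $\Zb$ is the $\bar\partial$-operator, and $Y$ is multiplication by
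$$y=y_w=\frac{we}{2g-2}.$$
The operators $Z$ and $\Zb$ preserve weights, and the curvature of $K^j\otimes L^w$ gives
\begin{equation}\label{comm}
Z\Zb-\Zb Z=Y+j\quad\mbox{on } E^j .
\end{equation}

We also fix a finite group $G$, possibly trivial, which acts on $L$ by holomorphic unitary bundle maps covering automorphisms of $\Sigma$. It commutes with all the operators above. \textit{All global functions and sections on $M$ are henceforth assumed to be $G$-invariant.}

\subsection{Deformations}\label{sec23}
A section $\phi$ of $E^{-2}$ with $|\phi|<1$ defines a CR structure on $\ker\theta$ through
$$Z_{\bar1}^\phi=\frac{Z_{\bar1}+\phi Z_1}{\sqrt{1-|\phi|^2}},\qquad \theta^1_\phi=\frac{\theta^1-\phi\,\theta^{\bar1}}{\sqrt{1-|\phi|^2}} .$$
We keep the contact form $\theta$. In this frame, $A(\phi)$ and $Q(\phi)$ are sections of $E^{-2}$, while $\Ob(\phi)$ is a function. By (\ref{structure}) and (\ref{QO}), they are polynomials in $(1-|\phi|^2)^{-1/2}$, $\phi$, $\bar\phi$ and the background derivatives of $\phi,\bar\phi$. If $Z,\Zb$ are given order one and $Y$ order two, each monomial has total order at most $2$, $4$ and $6$, respectively. We put $\widetilde Q(\phi)=Q(\phi)/(1-|\phi|^2)$.

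\begin{lemma}\label{identity}
For every complex-valued function $u\in C^2(M)$ one has
$$\int_Mu\,\Ob(\phi)=\langle D_\phi u,\widetilde Q(\phi)\rangle,$$
where
\begin{equation}\label{Dphi}
D_\phi u=\Zb^2u+\phi(Z\Zb+\Zb Z)u+\phi^2Z^2u-(Z\phi)\Zb u+(\Zb\phi)Zu-(Y\phi)u .
\end{equation}
\end{lemma}

\begin{proof}
The field $V=uT+i(\nabla_{\bar1}u)Z_1-i(\nabla_1u)Z_{\bar1}$ is characterized by $\theta(V)=u$ and $\mathcal L_V\theta\equiv0$ mod $\theta$. Hence it does not depend on the CR structure. For any of our structures, (\ref{structure}) gives
\begin{align*}
[V,Z_{\bar1}]&=-i(\nabla_{\bar1}\nabla_{\bar1}u-iAu)Z_1+(i\nabla_{\bar1}\nabla_1u-\omega(V))Z_{\bar1},\\
[V,Z_1]&=i(\nabla_1\nabla_1u+i\bar Au)Z_{\bar1}-(i\nabla_1\nabla_{\bar1}u-\omega(V))Z_1 .
\end{align*}
We compute $i(\theta^1-\phi\,\theta^{\bar1})([V,Z_{\bar1}+\phi Z_1])$ in two ways. The background structure yields (\ref{Dphi}). The deformed structure yields $(1-|\phi|^2)(\nabla_{\bar1}\nabla_{\bar1}u-iAu)$, with the connection and torsion of $\phi$. Since $\Ob$ is real, $\Ob=\nabla_{\bar1}\nabla_{\bar1}\bar Q-iA\bar Q$, and two integrations by parts finish the proof.
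\end{proof}

Note that $\bar\phi$ does not occur in (\ref{Dphi}). Thus, if $\phi$ has only weights $\ge0$ and $u$ has only weights $\ge m$, then $D_\phi u$ has only weights $\ge m$.

\subsection{Function spaces}\label{sec24}
The Folland-Stein space $S^k$ consists of the sections whose derivatives by words in $Z,\Zb$ of length at most $k$ belong to $L^2$. For functions and even $k$, its norm is equivalent to $\|(1+\Delta_b)^{k/2}u\|_{L^2}$, where $\Delta_b=-Z\Zb-\Zb Z$, see \cite{FS}. Let $H^k$ be the ordinary Sobolev space. By (\ref{comm}), $S^{2k}\subset H^k$, so $S^4\subset C^0$. The Leibniz rule then shows that multiplication is bounded on $S^k$ for $k\ge8$.

We shall work in the Banach spaces
$$\cB^k=\Big\{v:\ \|v\|_k:=\sum_{j\ge0}\frac1{j!}\|Y^jv\|_{S^k}<\infty\Big\}\subset H^k\subset C^{k-2}.$$
They contain all smooth sections with finitely many weights. A bounded operator $S^k\to S^l$ which commutes with the circle action is bounded from $\cB^k$ to $\cB^l$. As $Y$ is a derivation, multiplication is bounded on $\cB^k$ for $k\ge8$. Expanding $(1-|\phi|^2)^{-1/2}$ in a power series, we see that $A$, $Q$, $\widetilde Q$ and $\Ob$ are real-analytic maps from a neighbourhood of $0$ in $\cB^{14}$ into $\cB^8$.

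Finally, for a real function $f$ we set
$$\Pi f=\frac12f_0+\sum_{w>0}f_w,\qquad\mbox{so that}\qquad \Pi f+\overline{\Pi f}=f .$$
This Fourier multiplier has norm at most one on every $S^k$.

\section{Proof of Main Theorem}\label{sec3}

\subsection{The linearized problem}\label{sec31}
On functions of a fixed weight, $-Z\Zb$ is a non-negative elliptic operator over $\Sigma$. It has an orthonormal basis of eigenfunctions, with eigenvalues tending to infinity. If $-Z\Zb u=\lambda u$ and $Yu=yu$, repeated use of (\ref{comm}) gives $\Delta_bu=(2\lambda+y)u$ and
\begin{align}
Z\Zb^2u&=-(\lambda-y+1)\Zb u, & Z\Zb^3u&=-(\lambda-2y+3)\Zb^2u,\label{ladder}\\
Z^2\Zb^2u&=\lambda(\lambda-y+1)u, & \Zb^2Z^2u&=(\lambda+y)(\lambda+2y+1)u.\label{eigen}
\end{align}
The two operators in (\ref{eigen}) commute and are complex conjugate to each other. Hence
$$P=Z^2\Zb^4Z^2$$
is a real operator. It is the intertwining operator mentioned in the Introduction; see \cite{T} for factorizations of this kind. We introduce the spaces
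\begin{align*}
\cK_w&=\{u\in C^\infty(E^0)\mbox{ of weight }w:\ \Zb^2u=0\},\\
\cH_w&=\{s\in C^\infty(E^{-2})\mbox{ of weight }w:\ Z^2s=0\},\qquad \cH=\bigoplus_{w>0}\cH_w .
\end{align*}
Geometrically, $\cK_w$ describes holomorphic vector fields, and $\cH_w$ describes deformations of the surrounding complex surface. Let $\cN$ be the space of real $L^2$-functions $c+u+\bar u$, where $c\in\mathbb R$ and $u=\sum_{w>0}u_w$ with $u_w\in\cK_w$. The orthogonal projection onto $\cN$ commutes with $\Delta_b$ and with the circle action, so it is bounded on $\cB^k$ for even $k$. We denote by $\cB^k_\perp$ the space of real functions in $\cB^k$ orthogonal to $\cN$.

\begin{lemma}\label{inverse}
The following statements hold$:$
\begin{enumerate}
\item[{\rm (i)}] $P:\cB^{16}_\perp\to\cB^8_\perp$ is an isomorphism$;$
\item[{\rm (ii)}] on sections of $E^{-2}$ with positive weights there is a bounded, weight-preserving operator $\mathcal R:S^6\to S^8$, whose values are functions orthogonal to all $\cK_w$, such that $I-\Zb^2\mathcal R$ is the orthogonal projection $\pi$ onto $\cH$.
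\end{enumerate}
\end{lemma}

\begin{proof}
We claim that there is $c>0$ such that every eigenfunction $u$ as above, with $y\ge0$ and $\Zb^2u\ne0$, satisfies
\begin{equation}\label{gap}
(\lambda+y)(\lambda+2y+1)\ge\lambda(\lambda-y+1)\ge c\,(1+2\lambda+y)^2 .
\end{equation}
The first inequality is clear. The middle term equals $\|\Zb^2u\|^2/\|u\|^2>0$, so for the finitely many weights with $y<4$ the second one follows from the discreteness of the spectrum. Let $y\ge4$. By (\ref{ladder}), $\|\Zb^3u\|^2=(\lambda-2y+3)\|\Zb^2u\|^2$, hence $\lambda\ge2y-3$. Therefore $\lambda\ge y+1$ and $\lambda-y+1\ge(\lambda-1)/2$, which proves (\ref{gap}).

By (\ref{eigen}), $\cK_0$ consists of the constants. Thus $P$ vanishes on $\cN$, and on $\cN^\perp$ its eigenvalues are comparable to those of $(1+\Delta_b)^4$; negative weights are treated by conjugation. This gives (i). For (ii) we take $\mathcal R=(Z^2\Zb^2)^{-1}Z^2$. The inverse is taken on the orthogonal complement of $\ker\Zb^2$, where it maps $S^4$ to $S^8$ by (\ref{gap}). Since $Z^2$ is the adjoint of $\Zb^2$, the operator $\Zb^2\mathcal R$ is the orthogonal projection onto $(\ker Z^2)^\perp$.
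\end{proof}

On sections of $E^{-2}$ we define
$$\cA=-\frac16\Zb^2Z^2+\frac23Y\Zb Z+\frac12Y-Y^2 .$$
For a $G$-equivariant line bundle $F\to\Sigma$, let $h(F)$ be the dimension of its space of invariant holomorphic sections.

\begin{lemma}\label{harmonic}
For $w>0$ there is an orthogonal splitting $\cH_w=\cH'_w\oplus\cH''_w$ such that
\begin{equation}\label{Aeigen}
\cA=\frac{y(1-2y)}2\ \mbox{ on }\cH_w',\qquad \cA=-\frac{y(1+2y)}6\ \mbox{ on }\cH_w'' .
\end{equation}
Moreover, $\dim\cH'_w=h(K^2L^{-w})$, while $\dim\cH''_w=h(KL^{-w})$ if $y<1$ and $\cH''_w=0$ if $y\ge1$. In particular, $\cH$ is finite-dimensional.
\end{lemma}

\begin{proof}
Let $\cH'_w$ be the kernel of $Z$ in $\cH_w$, and let $\mathcal V$ be the kernel of $Z$ on sections of $E^{-1}$ of weight $w$. These are the cokernels of $\bar\partial$ on $K^{-1}L^w$ and on $L^w$. By Serre duality, their dimensions are $h(K^2L^{-w})$ and $h(KL^{-w})$. For $\psi\in\mathcal V$, relation (\ref{comm}) gives
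$$Z\Zb\psi=(y-1)\psi,\qquad\|\Zb\psi\|^2=(1-y)\|\psi\|^2 .$$
Hence $\cH''_w:=\Zb\mathcal V$ lies in $\cH_w$, is orthogonal to $\cH'_w$, and has the stated dimension. If $s\in\cH_w$ is orthogonal to $\cH''_w$, then $Zs\in\mathcal V$ and $\|Zs\|^2=-\langle s,\Zb Zs\rangle=0$, so $s\in\cH'_w$. Finally, $\Zb Z$ equals $0$ on $\cH'_w$ and $y-1$ on $\cH''_w$, which gives (\ref{Aeigen}).
\end{proof}

\begin{proposition}\label{linear}
Let $s\in\cH$ and let $f\in\cB^{16}$ be real. The derivatives at $0$ in the direction $\phi=s+\Zb^2\Pi f$ are
$$\dot A=-iY\phi,\qquad \dot Q=\cA s-\frac16\Zb^4Z^2f,\qquad\dot\Ob=-\frac16Pf .$$
\end{proposition}

\begin{proof}
We differentiate (\ref{structure}), using $\dot\theta^1=-\phi\,\theta^{\bar1}$, and find
$$\dot A=-iY\phi,\qquad\dot\omega=(\Zb\bar\phi)\theta^1-(Z\phi)\theta^{\bar1},\qquad\dot R=-Z^2\phi-\Zb^2\bar\phi .$$
Since $A=0$ and $R=-1$ at $0$, formula (\ref{QO}) gives
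$$\dot Q=\cA\phi-\frac16\Zb^4\bar\phi,\qquad\dot\Ob=Z^2\dot Q .$$
For an eigenfunction $u$, relations (\ref{ladder}) and (\ref{eigen}) show that
\begin{align*}
-6\cA\Zb^2u&=\big[(\lambda+4y)(\lambda-y+1)-3y+6y^2\big]\Zb^2u\\
&=(\lambda+y)(\lambda+2y+1)\Zb^2u=\Zb^4Z^2u .
\end{align*}
Thus $\cA\Zb^2=-\frac16\Zb^4Z^2$ on functions. We also have $\bar\phi=\bar s+Z^2\overline{\Pi f}$ and $\Zb^2\bar s=0$, and the formula for $\dot Q$ follows. The one for $\dot\Ob$ holds because $\cA s\in\cH$.
\end{proof}

\subsection{The restricted problem and a criticality principle}\label{sec32}
We call $(\Sigma,L,G)$ \textit{admissible} if there is an integer $m\ge2$ such that:
\begin{enumerate}
\item[(H1)] $h(L^w)=h(K^{-1}L^w)=0$ for $0<w<m$;
\item[(H2)] $y_w\ne\frac12$ for $w\ge m$;
\item[(H3)] there are $0<w',w''<m$ with $y_{w'}<\frac12$, $\cH'_{w'}\ne0$ and $\cH''_{w''}\ne0$.
\end{enumerate}
We assume this throughout the subsection. If $u\in\cK_w$, then $\Zb u$ is a holomorphic section of $K^{-1}L^w$. Hence (H1) implies
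\begin{equation}\label{nofields}
\cK_w=0\quad\mbox{for }0<w<m .
\end{equation}
We split $\cH=\cH_{<m}\oplus\cH_{\ge m}$ according to the weight. Given $s\in\cH_{<m}$, the restricted problem is to find $\sigma\in\cH_{\ge m}$ and $f\in\cB^{16}_\perp$ such that
\begin{equation}\label{restricted}
\phi=s+\sigma+\Zb^2\Pi f\qquad\mbox{satisfies}\qquad\Ob(\phi)\in\cN,\quad\widetilde Q(\phi)\perp\cH_{\ge m}.
\end{equation}

\begin{proposition}\label{solve}
For small $s\in\cH_{<m}$, problem {\rm(\ref{restricted})} has a solution $\phi(s)\in\cB^{14}$ which is real-analytic in $s$, and $\phi(s)=s+O(\|s\|^2)$.
\end{proposition}

\begin{proof}
Consider the real-analytic map which sends $(s,\sigma,f)$ to the pair formed by the orthogonal projections of $\widetilde Q(\phi)$ to $\cH_{\ge m}$ and of $\Ob(\phi)$ to $\cB^8_\perp$. The range of $\Zb^2$ is orthogonal to $\cH$, and $\cA s\in\cH_{<m}$. By Proposition \ref{linear}, the differential at the origin is therefore
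$$(s,\sigma,f)\mapsto\Big(\cA\sigma,-\frac16Pf\Big).$$
By (H2), (\ref{Aeigen}) and Lemma \ref{inverse} (i), it is an isomorphism in $(\sigma,f)$. It does not involve $s$, so the implicit function theorem gives $\sigma(s)$ and $f(s)$ of order $\|s\|^2$.
\end{proof}

Since $\cN$ is infinite-dimensional, infinitely many equations seem to be left. The next result shows that all but one hold automatically.

\begin{proposition}\label{critical}
For small $s\in\cH_{<m}$, the function $\Ob(\phi(s))$ is a constant $c(s)$. Writing $s=\sum(s'_w+s''_w)$ as in Lemma {\rm\ref{harmonic}}, one has
\begin{equation}\label{form}
{\rm Vol}(M)\,c(s)=\sum_{0<w<m}y_w^2\Big(\frac{2y_w-1}2\|s'_w\|_{L^2}^2+\frac{2y_w+1}6\|s''_w\|_{L^2}^2\Big)+O(\|s\|^3).
\end{equation}
\end{proposition}

\begin{proof}
Let $\phi=\phi(s)$. By (\ref{restricted}) and (\ref{nofields}),
$$\Ob(\phi)=c+v+\bar v,$$
where $c\in\mathbb R$, and $v\in S^8$ has only weights $\ge m$ and satisfies $\Zb^2v=0$. We must show that $v=0$.

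Put $B=D_\phi-\Zb^2$. By (\ref{Dphi}), $B:S^8\to S^6$ has norm $O(\|s\|)$. Since $\phi$ has only weights $\ge0$, the operator $\mathcal RB$ acts on the functions in $S^8$ with weights $\ge m$. For small $s$, a Neumann series gives such a function $u$ with
$$u+\mathcal RBu=v .$$
Applying $\Zb^2$ and Lemma \ref{inverse} (ii), we get $\Zb^2u+(I-\pi)Bu=0$, that is,
$$D_\phi u=\pi Bu\in\cH_{\ge m}.$$
Lemma \ref{identity} and the last condition in (\ref{restricted}) now give $\int_Mu\,\Ob(\phi)=0$. The functions $u$ and $uv$ have only positive weights, so their integrals vanish. Moreover, $u-v$ lies in the range of $\mathcal R$, which is orthogonal to $v$. Consequently,
$$0=\int_Mu\,\Ob(\phi)=\langle u,v\rangle=\|v\|_{L^2}^2 .$$

To compute the constant, we integrate (\ref{QO}). By Propositions \ref{linear} and \ref{solve}, $A(\phi)=-iYs+O(\|s\|^2)$ and
\begin{equation}\label{Qs}
Q(\phi)=\cA s+O(\|s\|^2).
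\end{equation}
Hence
$${\rm Vol}(M)\,c(s)=i\int_M\overline{A(\phi)}\,Q(\phi)=-\langle\cA s,Ys\rangle+O(\|s\|^3),$$
and (\ref{form}) follows from (\ref{Aeigen}).
\end{proof}

\subsection{Regularity and fillings}\label{sec33}
The weighted norms of \S\ref{sec24} control all derivatives along the fibres. In the remaining directions the equation is elliptic.

\begin{proposition}\label{smooth}
There is $\varepsilon>0$ with the following property. Let $\phi=s+\Zb^2\Pi f$, with $s\in\cH$ and $f\in\cB^{16}$ real. If $\sup|\phi|<\varepsilon$ and $\Ob(\phi)=0$, then $\phi$ is of class $C^\infty$.
\end{proposition}

\begin{proof}
Let $X^k$ be the space of sections $v$ with $Y^jv\in H^k$ for all $j$. For $k\ge2$ it is closed under products and under composition with smooth functions, and it is preserved by $\Pi$. We know that $f\in X^{16}$. We assume that $f\in X^k$ for some $k\ge16$, and prove that $f\in X^{k+1}$.

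Cover $M$ by finitely many charts $U\times S^1$, with isothermal coordinates $x\in U\subset\mathbb R^2$ and fibre angle $\vartheta$. In a chart, $\Pi$ acts only in $\vartheta$, so it commutes with derivatives and with multiplication by functions of $x$. Let $v=\chi f$, where $\chi\in C_0^\infty(U)$ is real. Any derivative of $f$ or $\Pi f$ containing at most seven $x$-derivatives belongs to $X^{k-7}$. By \S\ref{sec23}, $\Ob(\phi)$ is affine in the sixth derivatives of $\phi,\bar\phi$, with leading coefficients depending only on $x$ and $\phi$. Their values at $\phi=0$ are given by Proposition \ref{linear}. Therefore $\Ob(\phi)=0$ implies
\begin{equation}\label{local}
\Delta_x^4v={\rm Re}\sum_{|\alpha|=8}b_\alpha\,\partial_x^\alpha\Pi v+\rho,
\end{equation}
where $\rho\in X^{k-7}$, $b_\alpha\in X^{k-2}$ and $|b_\alpha|\le C|\phi|$, with $C$ independent of $k$.

We show by induction on $j$ that $\partial_\vartheta^jv$ has $k+1$ derivatives in $x$ in $L^2$. Let $\delta_\tau$ be a difference quotient in $x$ with step $\tau$, let $|\beta|=k-8$, and put $\tilde v=\delta_\tau\partial_x^\beta\partial_\vartheta^jv$. Then $\tilde v$ satisfies (\ref{local}) with a new remainder $\tilde\rho$, which is bounded in $L^2$ uniformly in $\tau$. Indeed, at most $k-7$ derivatives in $x$ fall on $\rho$ or on $b_\alpha$, and such derivatives of $b_\alpha$ are bounded. If one of them falls on $b_\alpha$, at most $k$ remain on $v$. If only $\vartheta$-derivatives fall on $b_\alpha$, the induction hypothesis applies. By Plancherel's theorem and $\|\Pi\|_{L^2\to L^2}\le1$,
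$$\sum_{|\alpha|=8}\|\partial_x^\alpha\tilde v\|_{L^2}\le C'\|\Delta_x^4\tilde v\|_{L^2}\le C''\varepsilon\sum_{|\alpha|=8}\|\partial_x^\alpha\tilde v\|_{L^2}+C'\|\tilde\rho\|_{L^2},$$
where $C',C''$ do not depend on $j$ or $k$. We fix $\varepsilon<\min\{1,1/(2C'')\}$, absorb the first term on the right, and let $\tau\to0$. This completes both inductions.
\end{proof}

The filling is obtained by the construction of \cite{BD,B}.

\begin{proposition}\label{fill}
Let $\phi\in\cB^{14}\cap C^\infty$ have only weights $\ge0$, with $|\phi|<1$. Then a neighbourhood of the closed unit disc bundle of $L^{-1}$ has a $G$-invariant complex structure which induces the CR structure $\phi$ on $M$, and for which the disc bundle is strictly pseudoconvex.
\end{proposition}

\begin{proof}
The definition of $\cB^{14}$ gives $\|\phi_w\|_{L^2}\le C\exp(-y_w)$. Since $\phi$ is smooth, interpolation yields $\|\phi_w\|_{H^k}\le C_k\exp(-y_w/2)$ for every $k$. We extend $\phi_w$ to $L^{-1}$ as a holomorphic monomial of degree $w$ on each fibre. Then $\sum\phi_w$ converges in $C^\infty$ near the closed disc bundle, and $|\phi|<1$ there by the maximum principle.

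Let $(z,\zeta)$ be holomorphic bundle coordinates in which the squared norm is $\exp(\kappa(z))|\zeta|^2$. The horizontal lift of $\partial_z$ is $W=\partial_z-\kappa_z\zeta\partial_\zeta$. We declare $\partial_{\bar\zeta}$ and $\overline W+\phi W$ to span the $(0,1)$-vectors. This defines a global almost complex structure. It is integrable because
$$[\partial_{\bar\zeta},\overline W+\phi W]=-\kappa_{\bar z}\,\partial_{\bar\zeta},$$
and it induces the structure $\phi$ on $M$. Along the path $t\phi$, $0\le t\le1$, the complex tangent plane of $M$ is always $\ker\theta$, so the Levi form never degenerates. It is positive for $t=0$, since $L^{-1}$ is negative, and hence also for $t=1$.
\end{proof}

\subsection{Special bundles and group actions}\label{sec34}
We now verify (H1)--(H3) in the cases of interest.

\begin{proposition}\label{groups}
Every manifold $N$ in Theorem {\rm\ref{main}} has the form $M/G$ for an admissible triple $(\Sigma,L,G)$ such that $G$ acts freely on $M$.
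\end{proposition}

\begin{proof}
(i) Let $\Sigma$ be any Riemann surface of genus $g$, let $G$ be trivial, and put $m=\lfloor(g-1)/e\rfloor+1$. For $0<w<m$ we have $we\le g-1$, so the effective classes form a proper subvariety of ${\rm Pic}^{we}(\Sigma)$. The map $L\mapsto L^w$ from ${\rm Pic}^e(\Sigma)$ to ${\rm Pic}^{we}(\Sigma)$ is onto. Hence a generic $L$ of degree $e$ has $h(L^w)=0$ for all these $w$. Since $K^{-1}L^w$ has negative degree, (H1) holds. For $w\ge m$ we have $y_w>\frac12$, which gives (H2). Finally, $y_1<\frac12$, and by Lemma \ref{harmonic} and the Riemann-Roch theorem,
$$\dim\cH'_1=3g-3-e>0,\qquad\dim\cH_1''=g-1-e>0 .$$
Thus (H3) holds with $w'=w''=1$.

(ii) The manifold $\Sigma(p,q,r)$ is the link of the normal surface $z_1^p+z_2^q+z_3^r=0$, on which $\mathbb C^*$ acts with weights $(qr,pr,pq)$. It is Seifert fibred over the sphere with cone points of orders $p,q,r$, see Milnor \cite{M}. This orbifold is hyperbolic, because
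$$a:=pqr-pq-qr-rp>0 .$$
So it equals $\Sigma/G$ for a closed Riemann surface $\Sigma$ of genus at least two and a finite group $G$. Pulling back the fibration, we obtain an equivariant line bundle $L$ for which $G$ acts freely on the complement of the zero section in $L^{-1}$, with quotient the punctured surface. In particular, $M/G\cong\Sigma(p,q,r)$.

By normality, $h(L^w)$ is the dimension of the part of degree $w$ of the ring $\mathbb C[z_1,z_2,z_3]/(z_1^p+z_2^q+z_3^r)$. The residue form $dz_1\wedge dz_2/z_3^{r-1}$ has weight $-a$ and no zeros on the punctured surface. Hence $K\cong L^a$ equivariantly, and $y_w=w/a$.

Let $m=pq$. Since $a\equiv-r(p+q)$ mod $m$, the number $a$ is prime to $m$. As $m\ge6$, there are $0<w',w''<m$ with
$$w'\equiv2a,\qquad w''\equiv a\pmod m .$$
We claim that
\begin{equation}\label{arith}
a>m\qquad\mbox{and}\qquad 2w'<a .
\end{equation}
This is clear if $a\ge2m$. The opposite inequality means $r(1-\frac1p-\frac1q)<3$. Under our assumptions it holds for just six triples, and (\ref{arith}) can be read off from the following table.

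\medskip
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$(p,q,r)$&$(2,3,13)$&$(2,3,17)$&$(2,5,7)$&$(2,5,9)$&$(3,4,5)$&$(3,4,7)$\\ \hline
$a$&7&11&11&17&13&23\\ \hline
$m$&6&6&10&10&12&12\\ \hline
$w'$&2&4&2&4&2&10\\ \hline
\end{tabular}
\end{center}
\medskip

The smallest positive degree in the ring is $m$, and $K^{-1}L^w=L^{w-a}$ is negative for $w<m$. This gives (H1). Exactly one of $p,q,r$ is even, so $a$ is odd and (H2) holds. Finally, $2a-w'$ and $a-w''$ are positive multiples of $m$. Hence powers of $z_3$ give nonzero invariant sections of $K^2L^{-w'}$ and $KL^{-w''}$. By (\ref{arith}), $y_{w'}<\frac12$ and $y_{w''}<1$, so (H3) follows from Lemma \ref{harmonic}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec35}
Let $(\Sigma,L,G)$ be given by Proposition \ref{groups}. By (H3), the Hermitian form in (\ref{form}) takes the value $-1$ at some $s'\in\cH'_{w'}$ and the value $1$ at some $s''\in\cH''_{w''}$. Therefore
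$$F(t,b)=t^{-2}\,{\rm Vol}(M)\,c\big(t(s'+bs'')\big)$$
extends to a real-analytic function near $(0,1)\in\mathbb R^2$, with $F(0,b)=b^2-1$. The implicit function theorem gives a real-analytic function $b(t)$ such that $b(0)=1$ and $F(t,b(t))=0$. We put
$$\phi_t=\phi\big(t(s'+b(t)s'')\big).$$
This is a continuous path in $\cB^{14}\subset C^{12}$ which starts at $0$. For small $t$, we have $\Ob(\phi_t)=0$ by Proposition \ref{critical}, and $\phi_t$ is smooth by Proposition \ref{smooth}. By (\ref{Qs}),
$$Q(\phi_t)=t\,\cA(s'+s'')+O(t^2).$$
The sections $s'$ and $s''$ are orthogonal eigenvectors of $\cA$ with nonzero eigenvalues. Hence $Q(\phi_t)\not\equiv0$ for small $t>0$.

Being $G$-invariant, $\phi_t$ descends to a CR structure $J_t$ on $N=M/G$, which solves (\textbf{OF}) for small $t>0$. Proposition \ref{fill} provides a filling of $M$ on which $G$ acts holomorphically, and freely away from the zero section. The quotient has finitely many singular points, all in the interior. Resolving them, we obtain the required complex surface.

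Finally, $\int_N|Q(J_t)|\,\theta\wedge d\theta$ is a CR invariant. It is continuous in $t$, zero for $t=0$ and positive for $t>0$, so it takes uncountably many values. The proof is complete. \hfill$\square$

\begin{remark}\rm
If $e\ge g-1$, then $y_w\ge\frac12$ for all $w>0$, and the form in (\ref{form}) is semidefinite. Thus the range $e\le g-2$ in Theorem \ref{main} (i) is the full range of the present method. We do not claim rigidity for the remaining circle bundles.
\end{remark}

\begin{remark}\rm
Our fillings contain a compact complex curve, coming from the zero section, so they are not domains in $\mathbb C^2$. Theorem \ref{main} does not decide whether an obstruction flat boundary of a bounded strictly pseudoconvex domain in $\mathbb C^2$ must be spherical. It shows that a proof of that statement has to use more than compactness, embeddability and the homology of the boundary.
\end{remark}

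\end{document}
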